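# Sharp minima and robust recovery from fast measurements at the Gaussian threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian measurements make a signal a sharp minimizer of a convex regularized problem once their number exceeds the statistical dimension of the critical cone. They are dense, however, and the fast operators known for general regularizers need more rows. We construct a random $m\times n$ operator that is applied in $O(n\log n)$ operations and satisfies Gordon's escape theorem, for every set and every $m\le n$, with the Gaussian constant up to a factor $1-\varepsilon$. It gives sharp minima and robust recovery at the Gaussian threshold for every convex regularizer and every signal. A second operator, of cost $n\,\mathrm{polylog}\,n$, matches Gaussian min–max values from both sides. It has the Gaussian phase transition, and it yields Johnson–Lindenstrauss and restricted isometry matrices with the optimal number of rows in near-linear time.

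## 1 Introduction

### 1.1 Problem statement

A signal $x_0\in\mathbb R^n$ is observed through $y=\Phi x_0+\omega$, where $\Phi\in\mathbb R^{m\times n}$ and $\|\omega\|\le\delta$. Its low complexity is encoded by a convex regularizer $J:\mathbb R^n\to\mathbb R_+$, such as the $\ell_1$ norm, the $\ell_1/\ell_2$ norm, the total variation or the nuclear norm. Without noise one solves

$$\min_x J(x)\quad\text{subject to}\quad \Phi x=\Phi x_0, \tag{1.1}$$

and with noise one of

$$\min_x J(x)\quad\text{subject to}\quad \|\Phi x-y\|\le\delta, \tag{1.2}$$

$$\min_x \tfrac12\|\Phi x-y\|^2+\mu J(x). \tag{1.3}$$

Fadili, Nghia and Tran [FNT23] showed that (1.2) and (1.3) recover $x_0$ at the linear rate $O(\delta)$ when $x_0$ is a sharp minimizer of (1.1). They also showed that sharpness is equivalent to

$$\operatorname{Ker}\Phi\cap\mathcal C_J(x_0)=\{0\},\qquad \mathcal C_J(x_0):=\{h : dJ(x_0)(h)\le0\}, \tag{1.4}$$

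where $dJ$ is the directional derivative. Non-sharp minimizers are studied further in [NPV24]. These criteria test a given operator. They leave open how few rows an operator needs in order to pass the test, a question that [FNT23] raises for group-sparsity.

For a matrix $\Gamma\in\mathbb R^{m\times n}$ with independent standard Gaussian entries, the answer is known. Let $w(T):=\mathbb E\sup_{h\in T}\langle g,h\rangle$ be the Gaussian width of $T\subset\mathbb S^{n-1}$. Gordon's escape theorem [G88] states that

$$\inf_{h\in T}\|\Gamma h\|\ge\sqrt m-1-w(T)-t\quad\text{with probability at least }1-e^{-t^2/2}. \tag{1.5}$$

Put $T_0:=\mathcal C_J(x_0)\cap\mathbb S^{n-1}$ and $w_0:=w(T_0)$. Then $w_0^2$ is within one of the statistical dimension of the critical cone, and recovery has a phase transition at $m\approx w_0^2$ [CRPW12, ALMT14].

A product with $\Gamma$ costs $mn$ operations, and first-order solvers need such a product at every step. Large problems therefore call for operators with a fast transform. The available guarantees for these are weaker in one of three ways.

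*Extra logarithms.* For general sets, randomly signed subsampled Fourier or Hadamard matrices work with $m\gtrsim w(T)^2\log^4n$ rows [ORS18]. Related circulant constructions also carry logarithmic factors [DMS24]. For subsampled Hadamard matrices some loss is unavoidable [T11, BLLMR19], despite progress on upper bounds for bounded orthonormal systems [HR17, BIK26].

*Few rows.* Johnson–Lindenstrauss and restricted isometry matrices with the optimal order of rows and cost $O(n\log n)$ are known for $m$ up to about $\sqrt n$ [AC09, AL09, AR14, JPSSS22]. A similar restriction appears for optimal sparse recovery from random convolutions [MRW18].

*Special models.* Linear subspaces admit fast embeddings of nearly minimal dimension [CDDR24]. Expanders attain the optimal order for the $\ell_1$ norm, with errors measured in $\ell_1$ [BGIKS08]. Subsampled unitary matrices reach linear sparsity on random supports [CZJDL26]. The structured matrices of [DSL22] match rotationally invariant ones for separable strongly convex problems with random signals. For general cones, the exact Gaussian threshold is known for dense matrices with independent entries [OT18].

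Experiments have long suggested that speed need not cost any measurements [DT09, MJGD13]. We ask whether one fast operator can attain the Gaussian threshold for all regularizers and all signals.

### 1.2 Contributions and relation to prior work

We answer this question positively.

- Our main result, Theorem 4.1, gives an operator of cost $O(n\log n)$ that satisfies (1.5) for every $T$ and every $m\le n$, with $\sqrt m-1$ replaced by $(1-\varepsilon)\sqrt m-2$. Hence $(1+\gamma)w_0^2$ fast measurements give a sharp minimum and robust recovery, for any fixed $\gamma>0$ (Corollary 4.3). No operator chosen independently of the problem can improve this count in general (Proposition 4.4). To our knowledge, no near-linear-time operator was known to achieve even $m=O(w(T)^2)$ for general sets over the whole range of $m$.

- For group-sparsity, the same construction recovers all signals at once with the optimal order of measurements, at every sparsity level (Corollary 4.5).

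- Theorem 5.1 gives an operator of cost $n\,\mathrm{polylog}\,n$ whose min–max values agree with the Gaussian ones from both sides. Its phase transition is the Gaussian one for every convex regularizer (Corollary 5.2). It also yields optimal Johnson–Lindenstrauss and restricted isometry matrices of cost $O(n\log n)$ for all $m\le n/\mathrm{polylog}\,n$ (Corollary 5.3).

The main construction has two stages. A fast tight frame cuts every vector into pieces, most of which have nearly the same norm. Small independent Gaussian matrices then measure the pieces. Gordon's comparison applies directly to this block structure, and tightness of the frame makes the width term exactly $w(T)$. No covering of $T$ is needed, so no constant is lost.

Several ingredients have precedents. Splitting a vector by an uncertainty principle and an extractor is due to Indyk [I07]. Stacked randomized Hadamard transforms are studied in [CN22]. Flattening followed by a sparse random matrix goes back to [AC09] and is used for subspaces in [CCKW22]. The advantage of asking only for a lower bound is emphasized for subspaces in [CEMT25], and a min–max theorem for several independent Gaussian matrices appears in [ABGVH24].

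**Remark 1.1.** For the operator of cost $O(n\log n)$ we prove only the lower bound, which is what recovery requires. Failure below the threshold and upper isometry bounds are proved for the second operator. Both operators are designed for the purpose, and the results say nothing about plain Fourier sampling. We have not optimized constants or run numerical experiments.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean and operator norms, $A^*$ for the adjoint, and $[q]=\{1,\dots,q\}$. The letter $C$ denotes absolute constants. The *cost* of a matrix is the number of arithmetic operations needed to apply it or its adjoint. When $p$ is a power of two, $H$ denotes the symmetric orthogonal Walsh–Hadamard matrix of order $p$. Its entries are $\pm p^{-1/2}$ and its cost is $O(p\log p)$.

### 2.1 Some convex analysis

A solution $x_0$ of (1.1) is *sharp* if $J(x)\ge J(x_0)+c\|x-x_0\|$ for some $c>0$ and all feasible $x$. Whenever $T_0$ or $w_0$ appears, we assume that $0\notin\partial J(x_0)$. For a norm this means $x_0\neq0$.

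**Lemma 2.1 (Criteria for recovery).**

(i) If $\alpha:=\min_{h\in T_0}\|\Phi h\|>0$, then $x_0$ is the unique and sharp solution of (1.1). Every solution $x_\delta$ of (1.2) satisfies $\|x_\delta-x_0\|\le2\delta/\alpha$. For $\mu$ proportional to $\delta$, the solutions of (1.3) converge to $x_0$ at the rate $O(\delta)$.

(ii) If $\min_{z\in\mathbb S^{m-1}}\max_{h\in T_0}\langle z,\Phi h\rangle>0$, then $x_0$ does not solve (1.1).

*Proof.* (i) Condition (1.4) holds, so sharpness and the rate for (1.3) follow from [FNT23, Section 3.2]. The vector $h=x_\delta-x_0$ satisfies $dJ(x_0)(h)\le J(x_\delta)-J(x_0)\le0$ and $\|\Phi h\|\le2\delta$. This gives the bound, as in [CRPW12].

(ii) If $x_0$ is a solution, then $\Phi^*z\in\partial J(x_0)$ for some $z\ne0$. Hence $\langle z,\Phi h\rangle\le dJ(x_0)(h)\le0$ on $T_0$, a contradiction. ∎

### 2.2 Some Gaussian comparison

**Lemma 2.2 (Gordon [G85]).** Let $X_{uv}$ and $Y_{uv}$ be continuous centered Gaussian processes on a product of two compact sets. Suppose that

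$$\mathbb E(X_{uv}-X_{u'v'})^2\le\mathbb E(Y_{uv}-Y_{u'v'})^2$$

for all indices, with equality when $u=u'$. Then $\mathbb E\min_u\max_vX_{uv}\ge\mathbb E\min_u\max_vY_{uv}$.

For compact $T\subset\mathbb S^{n-1}$, we use the standard estimates [G85, G88]

$$\begin{gathered}\mathbb E\min_{h\in T}\|\Gamma h\|\ge\sqrt m-1-w(T),\qquad \mathbb E\max_{h\in T}\|\Gamma h\|\le\sqrt m+w(T),\\ \mathbb E\min_{z\in\mathbb S^{m-1}}\max_{h\in T}\langle z,\Gamma h\rangle\ge w(T)-\sqrt m.\end{gathered} \tag{2.1}$$

The next lemma is a min–max form of Chatterjee's bound [C05]; see also [PT23].

**Lemma 2.3 (Comparison with an error term).** Let $X,Y$ be centered Gaussian arrays indexed by a finite set $\mathcal U\times\mathcal V$ of cardinality $M$. Suppose that their covariances differ entrywise by at most $\Delta$. Then, for any real numbers $c_{uv}$,

$$\Big|\mathbb E\min_u\max_v(X_{uv}+c_{uv})-\mathbb E\min_u\max_v(Y_{uv}+c_{uv})\Big|\le4\sqrt{\Delta\log M}.$$

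*Proof.* For $\beta>0$, the function $F(z)=-\beta^{-1}\log\sum_u\big(\sum_ve^{\beta z_{uv}}\big)^{-1}$ is within $\beta^{-1}\log M$ of $\min_u\max_vz_{uv}$. It is a soft minimum of soft maxima. Each of these has a probability vector as gradient and a Hessian of entrywise $\ell_1$ norm at most $2\beta$. The Hessian of $F$ therefore has entrywise $\ell_1$ norm at most $4\beta$.

Gaussian interpolation gives $|\mathbb EF(X+c)-\mathbb EF(Y+c)|\le2\beta\Delta$. Minimizing $2\beta\Delta+2\beta^{-1}\log M$ over $\beta$ proves the claim. ∎

### 2.3 Some concentration estimates

A $\sigma$-Lipschitz function of independent standard Gaussian variables exceeds its mean by $\sigma t$ with probability at most $e^{-t^2/2}$. By Talagrand's inequality, a convex $\sigma$-Lipschitz function of independent random signs exceeds its mean by $C\sigma t$ with probability at most $e^{-t^2}$, for $t\ge1$. Both facts are in [L01].

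Let $\Sigma_k$ denote the set of unit vectors in $\mathbb R^N$ with at most $k$ nonzero entries.

**Lemma 2.4 (Rudelson–Vershynin [RV08]; see [FR13, Section 12.5]).** Let $k\le p\le N$, and let $a_1,\dots,a_p\in\mathbb R^N$ satisfy $\|a_i\|_\infty\le K$. For independent random signs $\xi_i$,

$$\mathbb E\sup_{v\in\Sigma_k}\Big|\sum_i\xi_i\langle a_i,v\rangle^2\Big|\le CK\sqrt k\,\log^2(8N)\sup_{v\in\Sigma_k}\Big(\sum_i\langle a_i,v\rangle^2\Big)^{1/2}.$$

## 3 Fast splittings of Euclidean space

**Definition 3.1 (Splitting).** An *$\eta$-splitting* of $\mathbb R^n$ consists of linear maps $B_1,\dots,B_q$ on $\mathbb R^n$ and positive weights $\pi_1,\dots,\pi_q$ with sum one, such that for all $x$

$$\sum_l\pi_l\|B_lx\|^2=\|x\|^2,\qquad \sum_l\pi_l\|B_lx\|\ge(1-\eta)\|x\|. \tag{3.1}$$

It is *uniform* if all weights equal $1/q$. Its cost is that of the map $x\mapsto(B_1x,\dots,B_qx)$.

We construct a splitting of cost $O(n\log n)$ whose pieces have very small dimension.

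### 3.1 Flattening by Hadamard transforms

Let $p$ be a power of two and $L\ge1$ an integer. Put $N=Lp$ and $\ell=\log(8N)$. With independent diagonal matrices $D_1,\dots,D_L$ of random signs, define

$$Ux:=L^{-1/2}(HD_1x,\dots,HD_Lx)\in\mathbb R^N. \tag{3.2}$$

This map is an isometry.

**Lemma 3.2 (Flat part and small remainder).** There is an absolute constant $C_0\ge1$ such that the following holds with probability at least $1-e^{-\ell}$. For every $x$ with $\|x\|\le1$, one can write $Ux=u^\flat+u^\sharp$ with disjoint supports and

$$\|u^\flat\|_\infty\le\frac{C_0\ell^2}{\sqrt N},\qquad \|u^\sharp\|\le\frac{C_0}{\sqrt L}. \tag{3.3}$$

*Proof.* Let $k=\lceil p/\ell^4\rceil$, and put

$$A=\sqrt L\,U^*=[D_1H,\dots,D_LH],\qquad Z=\sup_{v\in\Sigma_k}\|Av\|.$$

We first show that $Z\le C_0$ with the stated probability. If $p<\ell^4$, then $k=1$ and $Z=1$. We may therefore assume that $k\le2p/\ell^4$.

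The rows $a_i$ of $A$ are independent and have entries of modulus $p^{-1/2}$. Moreover, $\sum_i\mathbb E\,a_ia_i^*=\mathrm{Id}$. Symmetrization and Lemma 2.4 give

$$\mathbb EZ^2\le1+C\ell^2\sqrt{k/p}\;\mathbb EZ\le1+C\,\mathbb EZ,$$

so $\mathbb EZ\le C$.

The variable $Z$ is a convex function of the signs. For $v=(v_1,\dots,v_L)\in\Sigma_k$ and every $i$,

$$\sum_{t=1}^L(Hv_t)_i^2\le\|v\|_1^2/p\le k/p.$$

By the Cauchy–Schwarz inequality, $Z$ is Lipschitz with constant $\sqrt{k/p}\le\sqrt2/\ell^2$. Talagrand's inequality gives $Z\le C_0$ with probability at least $1-e^{-\ell}$.

Let $u^\sharp$ consist of the $k$ largest entries of $Ux$ in modulus. By duality, $\|u^\sharp\|\le Z/\sqrt L$. Every other entry has modulus at most $Z/\sqrt{Lk}\le Z\ell^2/\sqrt N$. ∎

### 3.2 Splitting into small pieces

**Lemma 3.3 (One splitting step).** Let $p\ge2$, $0<\eta\le1/2$ and $\lambda=\log(p/\eta)$. There is a uniform $\eta$-splitting of $\mathbb R^p$ into $q$ maps with values in $\mathbb R^b$, where

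$$b\le C\eta^{-2}\lambda^5,\qquad qb\le C\eta^{-3}p\log(2\lambda).$$

Its cost is $O(\eta^{-1}p\log p+qb)$.

*Proof.* The restriction of a splitting to a subspace is a splitting, so we may assume that $p$ is a power of two. Take $L=\lceil2C_0^2/\eta\rceil$ and fix $U$ satisfying (3.3). Then $\ell\le C\lambda$. Put $\kappa=\lceil C_0^2\ell^4\rceil$.

If $N<\kappa$, the trivial splitting $q=1$, $B_1=\mathrm{Id}$ has the required properties. Otherwise set

$$q=\lfloor N/\kappa\rfloor,\qquad d=\lceil4\eta^{-2}\log(4e\kappa)\rceil.$$

Make $d$ copies of each of the $N$ coordinates, and send each copy independently to a uniformly random element of $[q]$. Let $B_lx$ list the copies of coordinates of $Ux$ sent to $l$, multiplied by $\sqrt{q/d}$. The first condition in (3.1) holds.

For $I\subset[q]$, let $\phi_j(I)$ be the fraction of the copies of coordinate $j$ sent into $I$. We claim that, with probability at least $1-1/\kappa$,

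$$\frac1q\sum_{j\in S}\phi_j(I)\le\frac{|I|}q+\frac\eta2\qquad\text{for all }I\subset[q]\text{ and all }S\subset[N]\text{ with }|S|=q. \tag{3.4}$$

For one pair $(I,S)$, Hoeffding's inequality bounds the failure probability by $e^{-\eta^2qd/2}\le(4e\kappa)^{-2q}$. There are at most $2^q(eN/q)^q\le(4e\kappa)^q$ pairs, which proves the claim.

The number of copies sent to a given $l$ is binomial with mean between $\kappa d$ and $2\kappa d$. By Chernoff's inequality, all these numbers are at most $b:=4\kappa d$, except with probability $Ne^{-\kappa d/3}\le e^{-\ell}$. Fix an assignment with both properties and pad the pieces with zeros. Since $qb\le4Nd$, the size and cost bounds follow.

Let $\|x\|=1$, and consider the probability vector $P_l=\|B_lx\|^2/q$. The numbers $(u_j^\flat)^2$ are at most $\kappa/N\le1/q$ and have sum at most one. Consequently, $\sum_j(u_j^\flat)^2\phi_j(I)$ is at most the average of the $q$ largest $\phi_j(I)$. Using (3.3) and (3.4), we get

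$$\sum_{l\in I}P_l=\sum_j(Ux)_j^2\,\phi_j(I)\le\|u^\sharp\|^2+\frac{|I|}q+\frac\eta2\le\frac{|I|}q+\eta.$$

Apply this to $I=\{l:P_l>1/q\}$. It follows that

$$\frac1q\sum_l\|B_lx\|=\sum_l\sqrt{P_l/q}\ge\sum_l\min(P_l,1/q)\ge1-\eta.\qquad\blacksquare$$

**Proposition 3.4 (Fast splitting with prescribed weights).** Let $n\ge16$, $0<\eta\le1/2$ and $\Lambda=\eta^{-1}\log\log n$. Let $\pi_1,\dots,\pi_q$ be any positive weights with sum one, where $q\le n$. There is a $2\eta$-splitting of $\mathbb R^n$ with these weights such that the dimensions of its pieces sum to at most $n\Lambda^C$. Its cost is $O(\eta^{-1}n\log n+n\Lambda^C)$.

*Proof.* Apply Lemma 3.3 to $\mathbb R^n$, obtaining $q_1$ maps with values in $\mathbb R^{b_1}$. Then $q_1b_1\le n\Lambda^C$ and $\log(b_1/\eta)\le C\Lambda$. Apply the lemma again to $\mathbb R^{b_1}$, obtaining $q_2$ maps with values in $\mathbb R^{b_2}$. Now $b_2\le\Lambda^C$ and $q_2b_2\le b_1\Lambda^C$.

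The $Q=q_1q_2$ compositions form a uniform $2\eta$-splitting $(W_i)_{i\le Q}$, because $(1-\eta)^2\ge1-2\eta$. It satisfies $Qb_2\le n\Lambda^C$. The first step costs $O(\eta^{-1}n\log n+n\Lambda^C)$. The $q_1$ applications of the second step together cost

$$O\big(q_1(\eta^{-1}b_1\log b_1+q_2b_2)\big)=O(n\Lambda^C).$$

It remains to change the weights. Partition $[0,1]$ into consecutive intervals of length $1/Q$, and also into consecutive intervals of lengths $\pi_1,\dots,\pi_q$. Let $\theta_{il}$ be the length of the overlap of the $i$th interval of the first partition with the $l$th of the second. At most $Q+q$ of these lengths are positive. Define

$$B_lx:=\big(\sqrt{\theta_{il}/\pi_l}\;W_ix\big)_{i:\,\theta_{il}>0}.$$

Then $\pi_l\|B_lx\|^2=\sum_i\theta_{il}\|W_ix\|^2$, and Jensen's inequality gives $\pi_l\|B_lx\|\ge\sum_i\theta_{il}\|W_ix\|$. Summing over $l$ proves (3.1) with $2\eta$ in place of $\eta$. The total dimension is at most $(Q+q)b_2\le n\Lambda^C$. ∎

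## 4 Sharp minima and robust recovery from fast measurements

### 4.1 An escape theorem at the cost of a fast Fourier transform

**Theorem 4.1 (Fast escape theorem).** Let $n\ge16$, $1\le m\le n$ and $0<\varepsilon<1$. There is a random matrix $\Phi\in\mathbb R^{m\times n}$, whose law depends only on $(n,m,\varepsilon)$, with the following properties.

(i) Its cost is $O\big(\varepsilon^{-1}n\log n+n(\varepsilon^{-1}\log\log n)^C\big)$, which is $O(n\log n)$ for fixed $\varepsilon$.

(ii) It has the Gaussian normalization $\mathbb E\|\Phi x\|^2=m\|x\|^2$ for all $x$.

(iii) For every nonempty $T\subset\mathbb S^{n-1}$ and every $t\ge0$, with probability at least $1-e^{-t^2/2}$,

$$\inf_{h\in T}\|\Phi h\|\ge(1-\varepsilon)\sqrt m-w(T)-2-t. \tag{4.1}$$

*Proof.* Put $r=\lceil8/\varepsilon^2\rceil$ and $q=\max\{1,\lfloor m/r\rfloor\}$. Write $m=r_1+\dots+r_q$ with integers $1\le r_l\le2r$. Take the splitting of Proposition 3.4 with $\eta=\varepsilon/4$ and weights $\pi_l=r_l/m$.

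Let $\Gamma_l$ be independent standard Gaussian matrices, where $\Gamma_l$ has $r_l$ rows and acts on the target space of $B_l$. Define

$$\Phi x:=(\Gamma_1B_1x,\dots,\Gamma_qB_qx). \tag{4.2}$$

The matrices $\Gamma_l$ have at most $2rn\Lambda^C$ entries in total, which proves (i). Statement (ii) is the first condition in (3.1).

To prove (iii), we may assume that $T$ is compact. The Cauchy–Schwarz inequality gives

$$\min_{h\in T}\|\Phi h\|\ge F:=\min_{h\in T}\sum_l\sqrt{\pi_l}\,\|\Gamma_lB_lh\|.$$

Since $\sum_l\pi_l\|B_lh\|^2=1$, the variable $F$ is a 1-Lipschitz function of the Gaussian entries. It therefore suffices to show that

$$\mathbb EF\ge(1-\varepsilon)\sqrt m-w(T)-2. \tag{4.3}$$

For $h\in T$ and $z=(z_l)\in\prod_l\mathbb S^{r_l-1}$, consider

$$X_{hz}=\sum_l\sqrt{\pi_l}\,\langle z_l,\Gamma_lB_lh\rangle,\qquad Y_{hz}=\sum_l\sqrt{\pi_l}\,\big(\|B_lh\|\langle g_l,z_l\rangle+\langle g_l',B_lh\rangle\big),$$

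where $g_l,g_l'$ are independent standard Gaussian vectors. Note that $F=\min_h\max_zX_{hz}$. Writing $u_l=B_lh$ and $u_l'=B_lh'$, we compute

$$\begin{aligned}&\mathbb E(Y_{hz}-Y_{h'z'})^2-\mathbb E(X_{hz}-X_{h'z'})^2\\&\qquad=\sum_l\pi_l\Big[\|u_l-u_l'\|^2-2\langle z_l,z_l'\rangle\big(\|u_l\|\|u_l'\|-\langle u_l,u_l'\rangle\big)\Big].\end{aligned}$$

Each bracket is at least $(\|u_l\|-\|u_l'\|)^2\ge0$, and it vanishes when $h=h'$. Lemma 2.2 yields

$$\mathbb EF\ge\mathbb E\min_{h\in T}\Big[\sum_l\sqrt{\pi_l}\,\|B_lh\|\,\|g_l\|+\langle\bar g,h\rangle\Big],\qquad \bar g:=\sum_l\sqrt{\pi_l}\,B_l^*g_l'. \tag{4.4}$$

The covariance of $\bar g$ is $\sum_l\pi_lB_l^*B_l=\mathrm{Id}$. Hence $\mathbb E\min_{h\in T}\langle\bar g,h\rangle=-w(T)$.

For the other term in (4.4), put $R^2=\sum_l(\|g_l\|-\sqrt{r_l})^2$. We have $\sqrt{\pi_lr_l}=\pi_l\sqrt m$. Both conditions in (3.1) then give, for every unit vector $h$,

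$$\sum_l\sqrt{\pi_l}\,\|B_lh\|\,\|g_l\|\ge\sqrt m\sum_l\pi_l\|B_lh\|-R\ge(1-\varepsilon/2)\sqrt m-R.$$

Finally,

$$\mathbb E(\|g_l\|-\sqrt{r_l})^2\le\mathbb E(\|g_l\|^2-r_l)^2/r_l=2.$$

Thus $\mathbb ER\le\sqrt{2q}\le\varepsilon\sqrt m/2+\sqrt2$, and (4.3) follows. ∎

**Remark 4.2.** The splitting is fixed in Theorem 4.1, and the probability refers only to the matrices $\Gamma_l$. The splitting is also easy to generate. Each random construction in Lemma 3.3 fails with probability at most $2e^{-\ell}+1/\kappa$, which tends to zero with $n$ at both levels. A successful choice serves every set $T$.

### 4.2 Sharp minima and robust recovery

**Corollary 4.3 (Recovery at the Gaussian threshold).** Let $0<\gamma\le1$, and let $\Phi$ be given by Theorem 4.1 with $\varepsilon=\gamma/16$. For any convex $J$ and any $x_0$, suppose that

$$m\ge\max\{(1+\gamma)w_0^2,\ 1024/\gamma^2\}.$$

Then, with probability at least $1-e^{-\gamma^2m/512}$, the signal $x_0$ is the unique and sharp solution of (1.1). On the same event, for every noise vector with $\|\omega\|\le\delta$, every solution of (1.2) satisfies

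$$\|x_\delta-x_0\|\le\frac{32\,\delta}{\gamma\sqrt m}.$$

For $\mu$ proportional to $\delta$, the solutions of (1.3) also converge at the rate $O(\delta)$.

*Proof.* We have $w_0\le(1-\gamma/4)\sqrt m$ and $2\le\gamma\sqrt m/16$. Taking $t=\gamma\sqrt m/16$ in (4.1) gives $\min_{h\in T_0}\|\Phi h\|\ge\gamma\sqrt m/16$. Apply Lemma 2.1(i). ∎

The next observation shows that the leading constant is optimal, even among dense operators.

**Proposition 4.4 (Optimality).** Let $M$ be any random $m\times n$ matrix with $m\le n$. Suppose that $w_0\ge\sqrt m+t$ for some $t>0$. There is an orthogonal matrix $O$ such that, with regularizer $J(O^*\cdot)$ and operator $M$, the signal $Ox_0$ solves (1.1) with probability at most $e^{-t^2/2}$.

*Proof.* Draw $O$ from the Haar measure, independently of $M$. The event in question is that $\operatorname{Im}(MO)^*$ meets $\partial J(x_0)$. This subspace is contained in a uniformly distributed subspace of dimension $m$, which has the law of $\operatorname{Im}\Gamma^*$. By Lemma 2.1(ii), (2.1) and Gaussian concentration, the event has probability at most $e^{-t^2/2}$. Fubini's theorem provides a fixed $O$. ∎

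**Discussion of related work.** Corollary 4.3 assumes no decomposability of $J$ and no randomness in the signal. Every bound on $w_0$ proved for Gaussian recovery therefore becomes a bound for fast recovery, including those for analysis priors and total variation. For example, a matrix of size $n_1\times n_2$ and rank $r$ has $w_0^2\le3r(n_1+n_2-r)$ for the nuclear norm [CRPW12]. Taking $1+\gamma$ times this many measurements gives robust recovery at cost $O(n_1n_2\log(n_1n_2))$. Compared with the general result of [ORS18], both the factor $\log^4n$ and the unspecified constant are removed from the recovery guarantee.

### 4.3 The case of group-sparsity

Divide the coordinates into $\nu$ groups of size $s$, and let $J$ be the $\ell_1/\ell_2$ norm. Let $\sigma_k(x)$ be the distance, in the norm $J$, from $x$ to the vectors with at most $k$ active groups. Below, $g_1$ is a standard Gaussian vector in $\mathbb R^s$.

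**Corollary 4.5 (Group-sparse recovery).** Let $1\le k\le\nu$.

(i) If $x_0$ has $k$ active groups, Corollary 4.3 applies with

$$w_0^2\le\inf_{\tau\ge0}\big\{k(s+\tau^2)+(\nu-k)\,\mathbb E(\|g_1\|-\tau)_+^2\big\}.$$

(ii) Let $\varepsilon=1/2$ and $m\ge Ck\big(s+\log(e\nu/k)\big)$. With probability at least $1-e^{-m/128}$, simultaneously for all $x_0\in\mathbb R^n$ and all $\|\omega\|\le\delta$, every solution of (1.2) satisfies

$$\|x_\delta-x_0\|\le\frac{2\sigma_k(x_0)}{\sqrt k}+\frac{16\,\delta}{\sqrt m}.$$

*Proof.* (i) For $h\in T_0$ and $v\in\partial J(x_0)$ we have $\langle g,h\rangle\le\|g-\tau v\|$. Hence $w_0^2\le\mathbb E\operatorname{dist}^2(g,\tau\partial J(x_0))$, which is the expression in braces.

(ii) Let $T=\{h\in\mathbb S^{n-1}:J(h)\le3\sqrt k\}$ and $\tau=\sqrt s+\sqrt{2\log(\nu/k)}$. Gaussian concentration gives $\mathbb E(\|g_1\|-\tau)_+^2\le2k/\nu$. Split each group of $g$ into its projection on the ball of radius $\tau$ and a remainder. This gives $w(T)\le3\tau\sqrt k+\sqrt{2k}$, so $w(T)+2\le\sqrt m/4$. By (4.1), with the stated probability, $\|\Phi h\|\ge\sqrt m/8$ on $T$.

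Put $h=x_\delta-x_0$. The inequality $J(x_0+h)\le J(x_0)$ implies $J(h)\le2\sqrt k\|h\|+2\sigma_k(x_0)$. If $\|h\|>2\sigma_k(x_0)/\sqrt k$, then $h/\|h\|\in T$. In that case $\|h\|\le8\|\Phi h\|/\sqrt m\le16\delta/\sqrt m$. ∎

For $s=1$, part (ii) is the classical uniform $\ell_2/\ell_1$ guarantee. It holds here with $O(k\log(en/k))$ rows and cost $O(n\log n)$ for every $k$.

## 5 Two-sided universality in near-linear time

We now flatten both the signal and the dual variable. Let $T$ and $S$ be nonempty subsets of the unit balls of $\mathbb R^n$ and $\mathbb R^m$, and let $\psi_1,\psi_2$ be bounded functions on them. For $M\in\mathbb R^{m\times n}$, let $V(M)$ be one of the three values obtained by applying

$$\inf_{x\in T}\sup_{z\in S},\qquad \inf_{z\in S}\sup_{x\in T},\qquad \sup_{x\in T}\sup_{z\in S}$$

to $\langle z,Mx\rangle+\psi_1(x)+\psi_2(z)$.

### 5.1 Comparison of min–max values

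**Theorem 5.1 (Fast Gaussian min–max values).** Let $n\ge16$, $1\le m\le n$ and $0<\varepsilon<1$. There is a random matrix $\Psi\in\mathbb R^{m\times n}$ of cost $O\big(n(\varepsilon^{-1}\log n)^C\big)$, whose law depends only on $(n,m,\varepsilon)$, with the following property. For every $V$ as above and every $t\ge0$,

$$|V(\Psi)-\mathbb EV(\Gamma)|\le\varepsilon\sqrt n+3t$$

with probability at least $1-3e^{-t^2/2}-1/n$.

*Proof.* Embed $\mathbb R^m$ and $\mathbb R^n$ in $\mathbb R^p$, where $p<2n$ is a power of two. It suffices to construct a $p\times p$ matrix and retain its $m\times n$ corner. We also take $\Gamma$ to be $p\times p$.

*Step 1: construction.* For a sufficiently large absolute constant $C_1$, put

$$\Lambda=\lceil C_1\varepsilon^{-1}\log n\rceil,\qquad d=\Lambda^{16},\qquad L=\Lambda^{20}.$$

Fix $U$ satisfying (3.3), with $N=Lp$ and $\ell=\log(8N)$. Then $\ell\le C\Lambda$, where $C$ does not depend on $C_1$. Write $K=C_0\ell^2$.

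Choose shifts $\sigma_1,\dots,\sigma_d\in\mathbb Z_N$ such that

$$\Big|\frac1d\sum_{c=1}^d e^{2\pi \mathrm ij\sigma_c/N}\Big|\le\rho:=4\sqrt{\ell/d}\qquad\text{for all }j\in\mathbb Z_N\setminus\{0\}. \tag{5.1}$$

By Hoeffding's inequality, independent uniform shifts satisfy (5.1) with probability at least $1-4Ne^{-4\ell}$. With independent standard Gaussian variables $g_{cj}$, define $G$ and $\Psi$ by

$$\langle f,Gu\rangle=\sqrt{N/d}\sum_{c,j}g_{cj}f_ju_{j+\sigma_c},\qquad \Psi=U^*GU.$$

The cost is $O(N\log p+Nd)=O(n\Lambda^{36})$.

*Step 2: reduction to a net.* Round $x$ and $z$ to a $1/L$-net of the unit ball with at most $(3L)^p$ points. On each cell, replace each penalty by its infimum or supremum, according to the operation applied to that variable. The problem becomes a finite min–max problem, and the logarithm of its number of indices is at most $2p\ell$.

Rounding changes $V(M)$ by at most $2\|M\|/L$. For $\Gamma$, the expected change is at most $4\sqrt p/L$.

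Except with probability $1/n$, all $|g_{cj}|$ are at most $3\sqrt\ell$. On this event,

$$\|\Psi\|\le\|G\|\le3\sqrt{Nd\ell}. \tag{5.2}$$

*Step 3: removal of the remainders.* For net points $x,z$, write $Ux=u^\flat+u^\sharp$ and $Uz=f^\flat+f^\sharp$ as in (3.3). Then

$$\langle z,\Psi x\rangle=\langle f^\flat,Gu^\flat\rangle+\big[\langle f^\flat,Gu^\sharp\rangle+\langle f^\sharp,Gu^\flat\rangle\big]+\langle f^\sharp,Gu^\sharp\rangle. \tag{5.3}$$

By (5.2), the last term and the rounding error are together at most

$$C\|G\|/L\le C\sqrt{pd\ell/L}\le C\sqrt p\,\Lambda^{-3/2}.$$

The variance of $\langle f,Gu\rangle$ is bounded by both $N\|f\|_\infty^2\|u\|^2$ and $N\|f\|^2\|u\|_\infty^2$. The bracket in (5.3) therefore has standard deviation at most $2C_0K/\sqrt L\le1$. Its maximum modulus over the net has expectation at most

$$CK\sqrt{p\ell/L}\le C\sqrt p\,\Lambda^{-15/2}.$$

It exceeds this bound by $t$ with probability at most $e^{-t^2/2}$.

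*Step 4: comparison of the flat parts.* The operator that averages over the shifts fixes constant vectors. By (5.1), it has norm at most $\rho$ on their orthogonal complement. Thus, for $a,b\in\mathbb R^N$,

$$\Big|\frac Nd\sum_{c,j}a_jb_{j+\sigma_c}-\sum_ja_j\sum_jb_j\Big|\le\rho N\|a\|\|b\|.$$

For two pairs of net points, take $a_j=f_j^\flat f_j'^\flat$ and $b_j=u_j^\flat u_j'^\flat$. Both vectors have norm at most $K/\sqrt N$. Hence

$$\big|\mathbb E\langle f^\flat,Gu^\flat\rangle\langle f'^\flat,Gu'^\flat\rangle-\langle f^\flat,f'^\flat\rangle\langle u^\flat,u'^\flat\rangle\big|\le\rho K^2.$$

Since $U$ is an isometry, (3.3) gives $|\langle u^\flat,u'^\flat\rangle-\langle x,x'\rangle|\le2C_0/\sqrt L$, and the same holds for $f$ and $z$. The covariances of $\langle f^\flat,Gu^\flat\rangle$ and $\langle z,\Gamma x\rangle$ therefore differ by at most

$$\Delta=\rho K^2+4C_0/\sqrt L\le C\Lambda^{-7/2}.$$

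By Lemma 2.3, the two expected min–max values on the net differ by at most $C\sqrt{\Delta p\ell}\le C\sqrt p\,\Lambda^{-5/4}$.

The flat process has variance at most $1+\Delta\le4$. Its min–max value is thus within $2t$ of its mean, except with probability $2e^{-t^2/2}$. The errors not involving $t$ sum to at most $C\sqrt p/\Lambda$, which is at most $\varepsilon\sqrt n$ for large $C_1$. ∎

### 5.2 Phase transition and optimal embeddings

**Corollary 5.2 (Phase transition for every convex regularizer).** Use $\Psi$ as the sensing operator in (1.1), and put $R=\varepsilon\sqrt n+3t+1$. Each of the following holds with probability at least $1-3e^{-t^2/2}-1/n$.

(i) If $\sqrt m>w_0+R$, then $x_0$ is the unique and sharp solution.

(ii) If $\sqrt m<w_0-R$, then $x_0$ is not a solution.

*Proof.* Apply Theorem 5.1 with $T=T_0$, $S=\mathbb S^{m-1}$ and zero penalties. The conclusions follow from (2.1) and Lemma 2.1. ∎

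With $\varepsilon=1/\log n$ and $t=\sqrt{\log n}$, the cost is $n\,\mathrm{polylog}\,n$ and the transition occurs at $m=w_0^2+o(n)$. Outside this window, optimality, uniqueness and sharpness hold together or fail together with high probability.

**Corollary 5.3 (Optimal embeddings in near-linear time).** Let $0<\varepsilon\le1/2$, and let $T\subset\mathbb S^{n-1}$ be finite with $|T|\ge2$. Suppose that $C\varepsilon^{-2}\log|T|\le m\le n$. There is a random $m\times n$ matrix $M$, whose law depends only on $(n,m,\varepsilon)$, of cost

$$O\big(n\log n+m(\varepsilon^{-1}\log n)^C\big),$$

such that $\big|\|Mx\|-1\big|\le\varepsilon$ for all $x\in T$ with probability at least $0.9$. In particular, $O(\varepsilon^{-2}k\log(en/k))$ rows suffice, at this cost, for the restricted isometry property of order $k$ with constant $\varepsilon$.

*Proof.* Put $n'=\min\{n,\lceil m\log^4n\rceil\}$. By [KW11], a normalized, randomly signed and subsampled Hadamard matrix with at least $C\varepsilon^{-2}\log|T|\log^4n$ rows preserves all norms on $T$ within a factor $1\pm\varepsilon/4$, with probability at least $0.99$. Its cost is $O(n\log n)$. Let $M_1$ be such a matrix with $n'$ rows, or the identity if $n'=n$.

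The set $T'=\{M_1x/\|M_1x\|:x\in T\}$ has width at most $\sqrt{2\log|T|}$. Take an independent $\Psi$ from Theorem 5.1 in dimension $n'$, with accuracy $(\varepsilon/8)\sqrt{m/n'}$. Apply the theorem with $t=4$ to the minimum and the maximum of $\|\Psi u\|$ on $T'$. By (2.1),

$$\big|\|\Psi u\|-\sqrt m\big|\le\sqrt{2\log|T|}+\varepsilon\sqrt m/8+13\le\varepsilon\sqrt m/2\qquad\text{for all }u\in T'.$$

Thus $M=m^{-1/2}\Psi M_1$ has the required distortion. The failure probabilities sum to less than $0.1$. The cost bound follows from $n'\le2m\log^4n$.

For the last assertion, let $T$ be the union of $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $k$. Then $\log|T|\le k\log(9en/k)$. On each such subspace, the norm of the quadratic form $\|Mx\|^2-\|x\|^2$ is at most twice its maximum modulus on the net. Rescaling $\varepsilon$ completes the proof. ∎

**Discussion of related work.** Corollary 5.2 gives, for a near-linear-time operator, the type of universality proved in [OT18] for matrices with independent entries. For fixed $\varepsilon$, Corollary 5.3 extends the range of optimal embeddings of cost $O(n\log n)$ from $m\lesssim\sqrt n$ [AL09, AR14, JPSSS22] to $m\le n/\mathrm{polylog}\,n$. Its cost is near-linear in the remaining range.

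## 6 Conclusion

The Gaussian number of measurements for sharp minima and robust recovery can be attained, up to a factor arbitrarily close to one, at the cost of a bounded number of fast Fourier transforms. One construction serves every convex regularizer and every signal. With polylogarithmic overhead, the Gaussian phase transition and two-sided singular value bounds can be reproduced as well.

Three questions remain. We do not know whether Theorem 5.1 holds at cost $O(n\log n)$. Our splittings are generated at random, and a deterministic construction of the same cost would be useful. Finally, it would be interesting to prove (4.1) for a subsampled product of a bounded number of randomly signed Hadamard matrices, which is simpler to implement than (4.2).
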